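\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BW}{\mathcal{D}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\length}{length}

\begin{document}

\title{The Maximal Volume of Links with a Given Crossing Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V(n)$ be the largest volume of a hyperbolic link with crossing number $n$, and let $v_8$ be the volume of the regular ideal octahedron. We prove that $V(n)=v_8n-\frac{7\pi}{3}\log n+O(1)$, and that the same formula holds for alternating knots. We show that the minimal diagrams of every geometrically maximal sequence of links converge locally to the infinite weave. It follows that geometrically maximal sequences of alternating links are diagrammatically maximal. We also show that only finitely many weaving knots have maximal volume for their crossing number.
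\end{abstract}

\maketitle

\section{Introduction}

A basic problem in hyperbolic knot theory is to estimate the volume of a link from a diagram. Champanerkar, Kofman, and Purcell (\cite{qdensity}, \cite{CKP}, and \cite{CKP2}) studied the ratio of the volume $\vol(K)$ to the crossing number $c(K)$, and Burton \cite{Burton} determined the limit points of this ratio (see also \cite{AdamsEtAl}). Behind this work lies the question of how much volume $n$ crossings can produce. In this paper we answer that question up to an additive constant.

\begin{definition}
The \textit{maximal volume} $V(n)$ is the largest volume of a hyperbolic link $K$ with $c(K)=n$.
\end{definition}

Let $v_8\approx 3.66386$ and $v_3\approx 1.01494$ be the volumes of the regular ideal octahedron and tetrahedron. D. Thurston \cite{DThurston} proved that $V(n)\leq v_8n$, and Adams \cite{AdamsBound} improved this to $V(n)\leq (n-5)v_8+4v_3$ for $n\geq5$. In the other direction, the estimates of \cite{CKP2} give weaving links of volume $v_8n-O(n^{1/3})$. We will see that the difference $v_8n-V(n)$ is logarithmic.

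\begin{definition}
A face of a link diagram $D$ is \textit{regular} if it has four sides and each side passes over at one end and under at the other. Let $b(D)$ be the total number of sides of the irregular faces.
\end{definition}

Every face of the infinite weave $\mathcal W$, the alternating link whose projection is the square lattice, is regular. Our main result is the following. Its two parts will be restated in Theorems \ref{thm:upper} and \ref{thm:lower}.

\begin{theorem}\label{thm:main}
We have $V(n)=v_8n-\frac{7\pi}{3}\log n+O(1)$. More precisely, there is a constant $C$ with the following properties.
\begin{enumerate}
\item If a hyperbolic link $K$ has a reduced diagram $D$ with $n$ crossings, then
$$\vol(K)\leq v_8n-\frac{7\pi}{3}\log n-\frac{b(D)}{1000}+C.$$
\item For every sufficiently large $n$ there is a hyperbolic alternating knot $K$ with $c(K)=n$ and
$$\vol(K)\geq v_8n-\frac{7\pi}{3}\log n-C.$$
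\end{enumerate}
\end{theorem}

The diagram in part (1) need not be alternating. The theorem shows that a minimal diagram of a link of volume $V(n)$ has a bounded number of irregular faces, however large $n$ is. We do not compute $C$.

Atkinson \cite{Atkinson} proved that a right-angled ideal polyhedron with $n$ vertices has volume at most $(n-4)v_8/2$; see \cite{EV} for later work. Theorems \ref{thm:CKP}, \ref{thm:lower}, and \ref{thm:upper} together give the sharp form of this bound.

\begin{corollary}
The largest volume of a right-angled ideal hyperbolic polyhedron with $n$ vertices is $\frac{v_8}{2}n-\frac{7\pi}{6}\log n+O(1)$.
\end{corollary}

A sequence of links $K_j$ with $c(K_j)\to\infty$ is \textit{geometrically maximal} if $\vol(K_j)/c(K_j)\to v_8$, and \textit{diagrammatically maximal} if $2\pi\log\det(K_j)/c(K_j)\to v_8$. Sufficient conditions for both properties appear in \cite{CKP}, where it is asked whether either property implies the other. Burton \cite{Burton} showed that two of the conditions for geometric maximality, being alternating and having no cycle of tangles, are not necessary. We show that convergence to $\mathcal W$ is necessary, in the following sense. A sequence of diagrams \textit{converges locally to} $\mathcal W$ if, for every $R$, the proportion of crossings lying at the center of an embedded $2R\times 2R$ grid of regular faces tends to $1$. The next theorem will be restated in Theorem \ref{thm:local}.

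\begin{theorem}\label{thm:IntroLocal}
Minimal diagrams of a geometrically maximal sequence of links converge locally to $\mathcal W$. If the links are alternating, then the sequence is diagrammatically maximal.
\end{theorem}

X.-S. Lin conjectured that weaving knots are among the knots of maximal volume for their crossing number, and \cite{CKP2} confirms this to first order. Corollary \ref{cor:weaving} shows that the exact statement fails for all but finitely many of them.

The proofs use several known ideas. We begin from the bipyramid decomposition of Adams \cite{AdamsBipyramids}. The growth process in Section \ref{sec:upper} adapts the vortex ball construction of Jerrard \cite{Jerrard} and Sandier \cite{Sandier} to a surface with cone points. The knots in part (2) are woven over a cube. They are modeled on the subdivided icosahedra with which Sleator, Tarjan, and W. Thurston \cite{STT} obtained ideal polyhedra with a logarithmic volume deficit.

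\section{Background}

The letter $C$ denotes a positive universal constant which may change from line to line. The constants implied by $O(\cdot)$ are also universal.

\subsection{Signed Volumes and Bipyramids}
Let $\Lambda$ be the Lobachevsky function, so that $v_8=8\Lambda(\pi/4)$. Let $\BW(z)=\im \mathrm{Li}_2(z)+\arg(1-z)\log|z|$ be the Bloch--Wigner function. We use the following standard facts (see \cite{Milnor} and \cite{Zagier}). The function $\BW$ is continuous on $\widehat\CC$, has the sign of $\im z$, and satisfies $|\BW|\leq v_3$, $\BW(1-z)=-\BW(z)$, and
\begin{equation}\label{eqn:dD}
d\BW=\log|z|\,d\arg(1-z)-\log|1-z|\,d\arg z.
\end{equation}
For $0<\theta<\pi$ we have $\BW(re^{i\theta})\leq 2\Lambda(\theta/2)$, with equality only when $r=1$.

Let $v(z_0,z_1,z_2,z_3)$ be the signed volume of the ideal tetrahedron with the given vertices. This function is alternating and M\"obius invariant, and $v(\infty,0,1,z)=\BW(z)$. The five-term relation reads
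\begin{equation}\label{eqn:five}
v(u,z_1,z_2,z_3)-v(u',z_1,z_2,z_3)=\sum_{j\in\Z/3}v(u,u',z_j,z_{j+1}).
\end{equation}

Let $K$ be a hyperbolic link with a reduced diagram $D$ and projection graph $G$. Write $S^3\backslash K=\mathbb H^3/\Gamma$. Choose points $N^+$ above and $N^-$ below the diagram, and lift them to points $\widetilde N^\pm\in\mathbb H^3$. For an edge $e$ of $G$, the direct arc from $N^\pm$ to $e$ lifts to an arc from $\widetilde N^\pm$ to a parabolic fixed point $p^\pm(e)\in\widehat\CC$. We call these points \textit{labels}. The two edges of the overpass at a crossing $c$ have the same label $p^+$, which we denote by $p^+(c)$. The underpass defines $p^-(c)$ in the same way. The arc from $N^+$ to $N^-$ through a face $f$ lifts to an arc from $\widetilde N^+$ to $g_f\widetilde N^-$ for some $g_f\in\Gamma$, and $p^+(e)=g_f\,p^-(e)$ for every side $e$ of $f$.

The link complement has a triangulation with one tetrahedron at each corner of each face \cite{Weeks}. The vertices of this tetrahedron are $N^+$, $N^-$, and ideal vertices on the two sides that meet at the corner. The tetrahedra in a face form its bipyramid \cite{AdamsBipyramids}. Sending $\widetilde N^\pm$ to arbitrary ideal points and straightening gives the following formula (see \cite{Francaviglia} and \cite{IK}).

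\begin{proposition}\label{prop:formula}
For a suitable orientation of $\widehat\CC$ and all $u^+,u^-\in\widehat\CC$, we have $\vol(K)=\sum_f V_f$. Here
$$V_f=\sum_{j\in\Z/k}v\big(u^+,\,g_fu^-,\,p^+(e_j),\,p^+(e_{j+1})\big),$$
where $e_1,\dots,e_k$ are the sides of $f$ in counterclockwise order.
\end{proposition}

The straightened tetrahedra may be degenerate or negatively oriented, and we make no assumption about them.

\subsection{The Flat Sphere of a Diagram}
Place a unit square, called a \textit{tile}, at each of the $n$ crossings, and glue tiles along their sides as the edges of $G$ prescribe. The result is a piecewise flat sphere $X$ of area $n$, in which $G$ is the union of the midlines of the tiles. The corners of the tiles are the \textit{centers} of the faces. The center of a $k$-gon has cone angle $k\pi/2$, and a quadrilateral face is a flat unit square.

For $A\subseteq X$, let $\kappa(A)\in\frac14\Z$ be the sum of the numbers $(4-k)/4$ over the face centers in $A$. Euler's formula gives $\kappa(X)=2$. Let $N_t(A)$ be the closed $t$-neighborhood of $A$. We need the classical inequality for parallel curves (see \cite{BZ} and \cite{Hartman}).

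\begin{lemma}\label{lem:parallel}
Let $A\subset X$ be compact, connected, equal to the closure of its interior, and bounded by finitely many segments and circular arcs. Suppose that $N_t(A)\neq X$, and that every cone point in $N_t(A)$ is interior to $A$. Then
$$\length(\partial N_t(A))\leq\length(\partial A)+2\pi(1-\kappa(A))\,t.$$
\end{lemma}
\begin{proof}
Except at finitely many distances, the boundary of the neighborhood consists of disjoint piecewise smooth curves whose corners are concave. Let $\omega_j$ be the absolute turning angles at the corners. The derivative of the length is $\int k_g-\sum2\tan(\omega_j/2)\leq\int k_g-\sum\omega_j$. By Gauss--Bonnet the right side is $2\pi\chi-2\pi\kappa(A)$, and $\chi\leq1$. Every boundary point is reached along a normal from the earlier boundaries, so the length has no upward jumps.
\end{proof}

\subsection{Right-Angled Polyhedra}
The first assertion below is a case of Andreev's theorem (\cite{Andreev}, \cite{Rivin2}). The second is due to Champanerkar, Kofman, and Purcell (\cite{CKP}, \cite{CKP3}), and rests on work of Agol, Storm, and W. Thurston \cite{AST}.

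\begin{theorem}\label{thm:CKP}
Let $G$ be a connected, simple, $4$-valent graph in $S^2$.
\begin{enumerate}
\item Suppose that every simple closed curve crossing $G$ in at most four points, none a vertex, has at most one vertex on one of its sides. Then $G$ is the $1$-skeleton of a right-angled ideal polyhedron.
\item If $G$ is the $1$-skeleton of a right-angled ideal polyhedron $P$, then an alternating link $K$ with projection graph $G$ is hyperbolic, and $\vol(K)\geq2\vol(P)$.
\end{enumerate}
\end{theorem}

For $|x|\leq\pi/4$ let $\Phi(x)=\Lambda(\frac\pi4+x)+\Lambda(\frac\pi4-x)$. This function is even and concave, and $\Phi''(0)=-2$. Hence
\begin{equation}\label{eqn:Phi}
\Phi(x)\geq v_8/4-x^2-Cx^4.
\end{equation}
The next lemma is a case of the variational principle for circle patterns (\cite{BS}, \cite{Rivin}).

\begin{lemma}\label{lem:variational}
Let $P$ be a right-angled ideal polyhedron with a vertex $c_0$. Call a face finite if it does not contain $c_0$. Assign numbers $x(e)=-x(\bar e)\in[-\frac\pi4,\frac\pi4]$ to the oriented edges of finite faces so that
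\begin{enumerate}
\item $x(e)=\pi/4$ if only the face to the left of $e$ is finite, and
\item the counterclockwise sum of $x$ around each finite $k$-gon is $(4-k)\pi/4$.
\end{enumerate}
Then $\vol(P)\geq\sum\Phi(x(e))$, where the sum is over the unoriented edges between two finite faces.
\end{lemma}
\begin{proof}
Put $c_0$ at $\infty$. A finite face $f$ lies on a hemisphere of some radius $r_f$. If $f$ is to the left of $e$, write the angle that $e$ subtends at the center of this hemisphere as $\frac\pi2+2x_0(e)$. Then $x_0$ satisfies the hypotheses, and the formula for the volume of an ideal pyramid \cite{Milnor} gives $\vol(P)=\sum\Phi(x_0(e))$.

If the face $f'$ to the right of $e$ is also finite, then $\tan(\frac\pi4+x_0(e))=r_{f'}/r_f$. Hence $\Phi'(x_0(e))=\log r_f-\log r_{f'}$. Collecting the coefficient of each $\log r_f$, we find from (1) and (2) that $\sum\Phi'(x_0(e))(x(e)-x_0(e))=0$. The lemma follows by concavity.
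\end{proof}

\section{Knots of Nearly Maximal Volume}

We begin with the examples. We weave a link over a cube at a slight angle, so that it has few components. A bounded number of modifications then turn it into a knot with a prescribed crossing number.

\begin{theorem}\label{thm:lower}
For every sufficiently large $n$ there is a right-angled ideal polyhedron $P$ with $n$ vertices whose $1$-skeleton is the projection of a hyperbolic alternating knot $K$ with $c(K)=n$, and
$$\vol(K)\geq2\vol(P)\geq v_8n-\frac{7\pi}{3}\log n-C.$$
\end{theorem}
\begin{proof}
Let $a$ be the largest integer with $6(a^2+1)+a\leq n$. Fold six squares of the lattice $(a+i)\Z[i]$ into a cube. The gluing maps preserve $\Z[i]$, so the cube is tiled by $6(a^2+1)$ unit squares. This is the Goldberg--Coxeter construction \cite{DD}. The midlines of the tiles form a $4$-valent graph whose faces are quadrilaterals, except for a triangle at each corner of the cube.

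By a \textit{strand} we mean the projection of a link component. Each strand is a closed geodesic whose length lies in $(a+i)\Z[i]\cap\Z=(a^2+1)\Z$. The total length is $12(a^2+1)$, so there are at most $12$ strands.

Let $c_0$ be a vertex nearest to the middle of one side of the cube. In the middle of each of the other five sides, add a rectangular strand which runs along sides of tiles and has side lengths between $a/100$ and $3a/4$. A $j\times k$ rectangle adds $2(j+k)$ vertices. At each corner it divides a quadrilateral into a triangle and a pentagon, and it divides the other faces it meets into quadrilaterals. In this way we can add any even number of vertices between $a$ and $14a$. Since $a\leq n-6(a^2+1)\leq13a+7$, we may arrange that there are $n+16$ or $n+17$ vertices. There are at most $17$ strands.

Now smooth $16$ or $17$ vertices, one at a time, so that $n$ remain. We use only \textit{available} vertices, meaning those at distance at least $100$ from $c_0$ and from all faces that are not quadrilaterals. Each smoothing creates a hexagon and two triangles adjacent to it. Boundedly many vertices are unavailable, so for large $a$ all but boundedly many vertices lie in one connected subgraph of available vertices. Every strand is long enough to meet this subgraph. Hence, if there are several strands, two of them cross at an available vertex, and we smooth it to join them. If there is one strand, we smooth any available vertex in the way that leaves one strand. The final graph $G$ is a knot projection.

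A curve crossing $G$ at most four times comes near at most one of the corners, rectangle corners, and smoothings. In each of these three local pictures, as in the square lattice, the dual graph is simple and its only $4$-cycles surround single vertices of $G$. Thus Theorem \ref{thm:CKP} provides $P$ and $K$ with $\vol(K)\geq2\vol(P)$. A reduced alternating diagram is minimal \cite{Lickorish}, so $c(K)=n$.

It remains to estimate $\vol(P)$. Let $\vartheta$ be the angular coordinate on the disks of radius $a/10$ about $c_0$ and the eight corners of the cube. Put $\alpha=-d\vartheta$ on the first disk and $\alpha=\frac16d\vartheta$ on the others. The periods sum to $-2\pi+8\cdot\frac\pi4=0$, so $\alpha$ extends to a closed $1$-form on the cube minus these nine points. By scaling, we may take $|\alpha|=O(1/a)$ outside the disks.

Let $x(e)=\int_e\alpha$. An edge of the square lattice that misses the origin subtends an angle of at most $\pi/4$ there, with equality for the eight edges bounding $[-1,1]^2$. It follows that $|x|\leq\pi/4$ and that condition (1) of Lemma \ref{lem:variational} holds. Condition (2) holds for the quadrilaterals and the eight corner triangles.

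Join each remaining triangle to its adjacent pentagon or hexagon by two dual paths, of lengths one and three, with all these paths edge-disjoint. Change $x$ by $\pi/8$ on each edge crossed, with the sign that increases the sum around the face being left. Now (2) holds for every finite face. We still have $|x|\leq\pi/4$, since $|x|\leq\pi/8$ on these edges before the change.

The edges outside the disks and the boundedly many modified edges contribute $O(1)$ to $\sum x(e)^2$. Inside the disks this sum is a Riemann sum for $\int|\alpha|^2$, with error $O(r^{-3})$ per tile at distance $r$ from the center. Therefore
$$\sum x(e)^2=\left(2\pi+8\cdot\frac1{36}\cdot\frac{3\pi}2\right)\log a+O(1)=\frac{7\pi}6\log n+O(1),$$
and similarly $\sum x(e)^4=O(1)$. There are $2n-12$ edges between finite faces. Lemma \ref{lem:variational} and (\ref{eqn:Phi}) give $\vol(P)\geq\frac{v_8}2n-\frac{7\pi}6\log n-C$.
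\end{proof}

\section{The Structure of Geometrically Maximal Links}\label{sec:structure}

We now turn to an arbitrary hyperbolic link $K$ with a reduced diagram $D$ of $n$ crossings, and we write $b=b(D)$. We will show that if $\vol(K)$ is large, then the labels of most faces nearly form squares.

For a cyclically ordered quadruple $\mathbf p=(p_1,\dots,p_4)$ in $\widehat\CC$ and a point $u$ not among them, define the \textit{deficiency}
\begin{equation}\label{eqn:deficiency}
\delta(u;\mathbf p)=\frac{v_8}2-\frac12\sum_{j\in\Z/4}v(u,p_{j-1},p_j,p_{j+1}).
\end{equation}
Applying (\ref{eqn:five}) to each term and canceling the diagonals, we obtain
\begin{equation}\label{eqn:change}
\delta(u';\mathbf p)-\delta(u;\mathbf p)=\sum_{j\in\Z/4}v(u,u',p_j,p_{j+1}).
\end{equation}

\begin{lemma}\label{lem:square}
There are constants $\delta_0,C_1>0$ such that $\delta=\delta(\infty;\mathbf p)$ has the following properties.
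\begin{enumerate}
\item We have $\delta\geq0$. If a term of the sum in (\ref{eqn:deficiency}) is not positive, then $\delta>0.3$.
\item If $\delta\leq\delta_0$, then $p_{j+1}-p_j=i^je^{\lambda+\lambda_j}$, where $\sum\lambda_j=0$ and $|\lambda_j|\leq C_1\sqrt\delta$. Moreover, the numbers $y_j=\im\lambda_j$ satisfy
$$\delta\geq\frac12\sum_j\left(y_j^2-C_1|y_j|^3\right).$$
\end{enumerate}
\end{lemma}
\begin{proof}
If a term is not positive, then $\delta\geq(v_8-3v_3)/2>0.3$. Otherwise the terms are $\BW(w_j)$, where $w_j=(p_{j-1}-p_j)/(p_{j+1}-p_j)$ lies in the upper half-plane. Since $\prod w_j=1$, the arguments of the $w_j$ sum to $2\pi$. By strict concavity of $\Lambda$ on $(0,\pi/2)$,
$$\sum\BW(w_j)\leq\sum2\Lambda\left(\tfrac12\arg w_j\right)\leq v_8,$$
with equality throughout only if every $w_j=i$. This proves (1).

If $\delta\leq0.1$, then each $\BW(w_j)\geq0.4$, which confines $w_j$ to a compact subset of the upper half-plane. Hence $w_j\to i$ as $\delta\to0$. For small $\delta$ the sides therefore have the stated form, with $\epsilon=\max|\lambda_j|$ small and $w_j=ie^{\lambda_{j-1}-\lambda_j}$. The sides sum to zero, so $\sum i^j\lambda_j=O(\epsilon^2)$. Thus $\lambda_j=\mu i^j+\nu(-1)^j+O(\epsilon^2)$ for some $\mu,\nu\in\CC$. From (\ref{eqn:dD}) we find
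$$\BW(ie^\xi)=\frac{v_8}4-\frac{\log2}2\im\xi-\frac{|\xi|^2}4+O(|\xi|^3).$$
The linear terms cancel in the sum, and we obtain
\begin{align*}
\delta&=\frac18\sum|\lambda_{j-1}-\lambda_j|^2+O(\epsilon^3)=|\mu|^2+2|\nu|^2+O(\epsilon^3),\\
Q:=\frac12\sum y_j^2&=|\mu|^2+2(\im\nu)^2+O(\epsilon^3).
\end{align*}
Hence $\epsilon\leq C\sqrt\delta$ and $Q\leq\delta+C\delta^{3/2}$. If $\delta<Q$, this gives $\delta\geq Q-CQ^{3/2}$, and if $\delta\geq Q$ the same inequality is trivial. This proves (2).
\end{proof}

From now on we replace the labels $p^-$ and the point $u^-$ by their complex conjugates, which reverses the signs of the volumes they span. Let $p$ be either $p^+$ or $p^-$. A \textit{viewpoint} for $p$ is a point $u\in\widehat\CC$ which is not a label. For a quadrilateral face $f$, let $\delta(u;f)$ be the deficiency of the labels of its sides, taken counterclockwise. If $f$ is regular, these are also the labels $p(c)$ of its four crossings, in the same cyclic order. Define
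$$\Delta(u)=\sum_{f\text{ regular}}\delta(u;f).$$
We add a superscript $\pm$ when both labelings are in use.

\begin{proposition}\label{prop:deficit}
For all viewpoints $u^+$ and $u^-$,
$$\vol(K)\leq v_8n-\Delta^+(u^+)-\Delta^-(u^-)-\frac b{500}.$$
\end{proposition}
\begin{proof}
We use Proposition \ref{prop:formula}. For a quadrilateral, (\ref{eqn:change}) gives
$$V_f=v_8-\delta^+(u^+;f)-\delta^-(u^-;f).$$
For a bigon $V_f=0$, for a triangle $V_f\leq2v_3$ by (\ref{eqn:five}), and for any $k$-gon $V_f\leq kv_3$. There are no monogons. Hence, when $k\neq4$,
$$V_f\leq v_8+\tfrac32(k-4)-\tfrac k{100}.$$
There are $n+2$ faces, $\sum(k-4)=-8$, and $2v_8<12$. If $b_1$ is the total number of sides of the faces with $k\neq4$, it follows that
\begin{equation}\label{eqn:sum}
\vol(K)\leq v_8n-\frac{b_1}{100}-\sum_{\text{quadrilaterals}}\left(\delta^+(u^+;f)+\delta^-(u^-;f)\right).
\end{equation}

At each corner of a face, one side passes over and the other under. So an irregular quadrilateral has a side $e$ which passes under at both of its ends $c$ and $c'$. The labels $p^+(c),p^+(e),p^+(c')$ occur consecutively in both faces along $e$, in opposite orders. Both faces are irregular. If both are quadrilaterals, then one has $\delta^+>0.3$ by Lemma \ref{lem:square}.

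Let $b_2$ be the number of irregular quadrilaterals with $\delta^+>0.3$. We have shown that there are at most $b_1+5b_2$ irregular quadrilaterals, so $b\leq5b_1+20b_2$. Thus $b_1/100+0.3\,b_2\geq b/500$, and the proposition follows from (\ref{eqn:sum}).
\end{proof}

We now fix one labeling $p$. The constant $\eta\in(0,\delta_0]$ below is chosen in Lemma \ref{lem:patch}.

\begin{definition}
Let $R$ be a positive integer. An \textit{$R$-patch} for a viewpoint $u$ is an orientation-preserving local isometry $[-3R,3R]^2\to X$ which sends the unit lattice squares to regular faces whose deficiencies, counted with multiplicity, sum to at most $\eta$. We denote the crossings of a patch by their coordinates in $\Z[i]$. Let $\gamma_r$ be the counterclockwise boundary of $[-r,r]^2$, and let $\Omega=[-2R,2R]^2$.
\end{definition}

\begin{lemma}\label{lem:patch}
If $\eta$ is small enough, then every $R$-patch for $u$ with $R\geq100$ has the following properties.
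\begin{enumerate}
\item There is a M\"obius coordinate in which $u=\infty$, the point $0$ is a viewpoint, and for all but at most $R/50$ integers $r\in[R,3R]$, every edge $cc'$ of $\gamma_r$ satisfies
\begin{equation}\label{eqn:straight}
|p(c)-c|\leq\frac R{100}\quad\text{and}\quad\left|\frac{p(c')-p(c)}{c'-c}-1\right|\leq\frac1{100}.
\end{equation}
We call such curves $\gamma_r$ straight.
\item The square $\Omega$ is embedded in $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $u=\infty$, and let $\rho_e=(p(c')-p(c))/(c'-c)$ for an edge $e=cc'$. By Lemma \ref{lem:square}, two sides $e,e'$ of a face $f$ satisfy $|\log(\rho_e/\rho_{e'})|\leq C\sqrt{\delta(u;f)}$.

Call a row or column of faces \textit{light} if its deficiencies sum to at most $100\eta/R$. At most $R/100$ rows and $R/100$ columns are not light. By the Cauchy--Schwarz inequality, $\log\rho_e$ varies by at most $C\sqrt\eta$ along a light row or column. Every light row meets every light column. After a similarity, we therefore have $|\rho_e-1|\leq C\sqrt\eta$ and $|p(c)-c|\leq C\sqrt\eta R$ on the union of the light rows and columns. A small translation makes $0$ a viewpoint. For small $\eta$, the curve $\gamma_r$ is straight whenever the two rows and two columns just inside it are light. This proves (1).

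Choose a straight $\gamma_r$ with $r>2R$. Any two of its vertices $c,c'$ are joined along it by an arc of length at most $2|c-c'|$. So (\ref{eqn:straight}) shows that they have different labels, and $\gamma_r$ is embedded in $X$. Cut $[-r,r]^2$ along the preimage of this simple closed curve. Each piece covers one of the two disks that the curve bounds in $X$, and so maps homeomorphically to it. The outermost piece is thus a disk, and must be all of $[-r,r]^2$. This proves (2).
\end{proof}

\begin{lemma}\label{lem:count}
Let $u$ be a viewpoint and let $S$ be a set of $m\geq0$ points of $X$. Let $\Delta_S$ be the total deficiency of the regular faces whose centers have distance more than $10R$ from $S$. Then at most $CR^2(m+b+\Delta_S)$ crossings fail to be the center of an $R$-patch for $u$.
\end{lemma}
\begin{proof}
Let $S'$ consist of $S$ and the centers of the irregular faces. It contains all cone points, so a shortest path to $S'$ is a straight segment. The angles at the points of $S'$ sum to at most $2\pi m+\pi b/2$. Hence $N_{20R}(S')$ has area at most $CR^2(m+b)$, which also bounds the number of crossings within $19R$ of $S'$.

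Each other crossing is the center of a local isometry from $[-3R,3R]^2$, all of whose faces are counted in $\Delta_S$. At most four such maps send a given lattice square to a given face. So the deficiency sums of all these maps add up to at most $CR^2\Delta_S$, and at most $CR^2\Delta_S/\eta$ of the maps are not patches.
\end{proof}

We can now prove Theorem \ref{thm:IntroLocal}.

\begin{theorem}\label{thm:local}
Minimal diagrams of a geometrically maximal sequence of links converge locally to $\mathcal W$. If the links are alternating, then the sequence is diagrammatically maximal.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:deficit}, $b+\Delta(u)=o(n)$ along the sequence, for any choice of viewpoints. Fix $R\geq100$ and apply Lemma \ref{lem:count} with $S$ empty. All but $o(n)$ crossings are centers of $R$-patches, and Lemma \ref{lem:patch} gives the first assertion.

For alternating links, use reduced alternating diagrams. The determinant is the number of spanning trees of the Tait graph, which has $n$ edges. All but $o(n)$ of these edges lie in the middle of large embedded pieces of the square lattice. So the Tait graphs have $n/2+o(n)$ vertices and converge locally to $\Z^2$. For connected graphs of bounded average degree converging locally to $\Z^2$, Lyons \cite{Lyons} proved that the logarithm of the number of spanning trees, divided by the number of vertices, tends to the tree entropy $v_8/\pi$ of $\Z^2$. Therefore $2\pi\log\det(K)/n\to v_8$.
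\end{proof}

The weaving link $W(\ell,m)$ is the closure of the $\ell$-braid $(\sigma_1\sigma_2^{-1}\sigma_3\cdots)^m$. It is hyperbolic for $\ell\geq3$ and $m\geq2$, and has crossing number $n=(\ell-1)m$.

\begin{corollary}\label{cor:weaving}
We have $\vol(W(\ell,m))\leq v_8n-n^{1/3}/C$. Hence only finitely many of these links have volume as large as that of every knot with the same crossing number.
\end{corollary}
\begin{proof}
Let $d=v_8n-\vol(W(\ell,m))$. The standard diagram has at least $2m$ triangles, so $m\leq Cd$ by Proposition \ref{prop:deficit}. Between the two rings of triangles, a circle of $m$ diagonals of faces closes up around the braid axis. By Lemma \ref{lem:patch} there is no $100m$-patch. Lemma \ref{lem:count} gives $n\leq Cm^2d\leq Cd^3$. The last assertion follows from Theorem \ref{thm:lower}.
\end{proof}

\section{The Maximal Volume of a Link}\label{sec:upper}

We keep the notation of Section \ref{sec:structure}. Proposition \ref{prop:deficit} holds for all viewpoints, so we look for one at which $\Delta$ is large. We take an $R$-patch with $R$ as large as possible and move the viewpoint to its middle. The faces inside the patch then have deficiency about $2\pi\log R$. Outside the patch, the cone points of $X$ force a further $\frac\pi3\log R$. Finally, if $R$ is much smaller than $\sqrt n$, then Lemma \ref{lem:count} supplies what is missing.

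\begin{lemma}\label{lem:inside}
In the coordinate of Lemma \ref{lem:patch}, the faces inside a straight curve $\gamma_r$ satisfy $\sum\delta(0;f)\geq2\pi\log R-C$.
\end{lemma}
\begin{proof}
Sum (\ref{eqn:change}) over these faces, with $u=\infty$ and $u'=0$. Interior edges cancel and $\delta(\infty;f)\geq0$. Hence $\sum\delta(0;f)\geq\sum\BW(z_e)$, where $z_e=p(c')/p(c)$ and $e=cc'$ runs over the $8r$ edges of $\gamma_r$. By (\ref{eqn:straight}), we have $\frac1{5R}\leq|1-z_e|\leq\frac2R$ and $\sum\arg z_e=2\pi$. The lemma follows, since
$$\BW(z_e)=-\im\mathrm{Li}_2(1-z_e)-\arg z_e\,\log|1-z_e|=\arg z_e\,\log R+O(1/R).\qedhere$$
\end{proof}

The next lemma bounds the deficiency from below in terms of the rate at which the labeled squares rotate. Given a viewpoint $u$ and a constant $\delta_1$, call a face \textit{good} if it is regular and $\delta(u;f)\leq\delta_1$. Call a tile \textit{good} if the faces at its four corners are good.

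\begin{lemma}\label{lem:phase}
There are constants $\delta_1>0$ and $C_2\geq1$ for which the following holds. Let $\Theta(x)=x^2-C_2x^3$, and use a coordinate with $u=\infty$. There is a continuous, piecewise smooth map $\psi$ from the union of the good tiles to $\R/\frac\pi2\Z$ such that:
\begin{enumerate}
\item We have $|d\psi|\leq1/(3C_2)$. On the tile at a crossing $c$, the map $\psi$ is within $1/10$ of $\arg(p(c')-p(c))$ for every edge $cc'$.
\item For any set of good tiles, the integral of $\frac14\Theta(|d\psi|)$ over them is at most the total deficiency of the faces at their corners, each face counted once.
\item If a region $A\subset X$ has piecewise smooth boundary lying in good tiles, then $\frac1{2\pi}\int_{\partial A}d\psi\equiv\kappa(A)\pmod 1$.
\end{enumerate}
\end{lemma}
\begin{proof}
At the center of a good face $f$, set $\psi=\im\lambda$, with $\lambda$ as in Lemma \ref{lem:square}. For a side $e=cc'$ of $f$ we have $\arg(p(c')-p(c))=\psi+y_{f,e}$ in $\R/\frac\pi2\Z$, where $y_{f,e}$ is one of the numbers $y_j$. Along the side of a tile which crosses $e$ from $f$ to $f'$, give $\psi$ the increment $h_e=y_{f,e}-y_{f',e}=O(\sqrt{\delta_1})$. The four increments around a good tile are small and sum to a multiple of $\pi/2$, so they sum to zero. We may thus extend $\psi$ bilinearly over the tile. Once $C_2$ is fixed, (1) holds for small $\delta_1$.

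Let $\Theta_1(x)=x^2-C_1|x|^3$, which is convex and nonnegative near $0$. Then
\begin{equation}\label{eqn:edge}
\tfrac12\Theta_1(y_{f,e})+\tfrac12\Theta_1(y_{f',e})\geq\Theta_1(h_e/2)\geq\tfrac14\Theta_1(h_e).
\end{equation}
A bilinear function on a tile satisfies $\int|d\psi|^2\leq\frac12\sum h_e^2$. It also satisfies $\sum|h_e|^3\leq C\int|d\psi|^3$, by equivalence of norms in finite dimensions. So if $C_2$ is large, then $\int\Theta(|d\psi|)\leq\frac12\sum\Theta_1(h_e)$ on each tile. Every side belongs to two tiles, and (2) follows from (\ref{eqn:edge}) and Lemma \ref{lem:square}.

For (3), let $w$ be a unit vector at a point of the tile at $c$, parallel to an edge $cc'$. Let $\widetilde\psi(w)\in\R/2\pi\Z$ be the lift of $\psi$ nearest to $\arg(p(c')-p(c))$. The labels of a good face nearly form a counterclockwise square. Hence $\widetilde\psi$ is continuous, and rotating $w$ by $\pi/2$ adds $\pi/2$ to it. Parallel transport around the boundary of a disk $A$ rotates $w$ by $2\pi\kappa(A)$. This proves (3) for disks. The general case follows by applying this to the complementary disks, since $\kappa(X)\in\Z$.
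\end{proof}

\begin{lemma}\label{lem:arithmetic}
Let $\beta\in\frac14\Z$ be positive, let $k\in\Z$, and put $q=k-\beta$. Then
$$\frac{q^2}\beta\geq\frac q3-\frac{k-1}{20}.$$
\end{lemma}
\begin{proof}
If $k\leq0$, the right side is negative. If $k=1$, then either $q\leq0$, or $q\geq\frac14$ and $\beta\leq\frac34$, and the inequality holds in both cases. If $k\geq2$, then
$$\frac{q^2}\beta-\frac q3=\frac{k^2}\beta+\frac{4\beta}3-\frac{7k}3\geq\left(\frac4{\sqrt3}-\frac73\right)k\geq-\frac k{40}\geq-\frac{k-1}{20}.\qedhere$$
\end{proof}

We now describe the growth process. Fix an $R$-patch with $R\geq100$. Let $Z$ be a union of closed tiles containing every cone point in its interior, and let $B$ be four times the number of these tiles. Assume that $B^4\leq R/10$.

At each moment there is a \textit{time} $\tau$ and a family of disjoint compact connected sets, called \textit{islands}. Each island $A$ has a \textit{size} $s(A)$, and we write $\beta(A)=1-\kappa(A)$. Initially $\tau=0$, the islands are the components of $Z$, and each has size $B^3$. We make two kinds of move.
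\begin{enumerate}
\item \textit{Free move.} If some island has $\beta(A)\leq0$, choose one and enlarge it through the sets $N_t(A)$. The sizes, the time, and the other islands do not change.
\item \textit{Timed move.} Otherwise let $\tau$ increase. Each size grows by $ds/d\tau=s$, and each island $A$ is enlarged through the sets $N_t(A)$ at the rate $dt/d\tau=s/(2\pi\beta(A))$.
\end{enumerate}
A move ends when islands touch. We then unite the touching islands and add their sizes. The process stops when the sizes sum to $R/10$. By Lemma \ref{lem:parallel}, we have $\length(\partial A)\leq s(A)$ throughout. We also have $s(A)\geq B^3e^\tau$.

\begin{lemma}\label{lem:growth}
The process stops after at most $B$ moves, at a time $\tau\geq\log\frac R{10B^4}$. The final islands meet at most $R/3$ of the curves $\gamma_r$ with $r\in\Z$ and $R\leq r<2R$.
\end{lemma}
\begin{proof}
Let $U$ be the union of the islands, so that $\length(\partial U)\leq R/10$. The area of $U\cap\Omega$ varies continuously and is initially less than $R^2$. By the isoperimetric inequality in a square, a subset of $\Omega$ of area $R^2$ has boundary of length at least $R$ in the interior of $\Omega$. So the area remains less than $R^2$.

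In particular a free move cannot cover $X$, and must end with islands touching. Every move but the last thus lowers the number of islands. The sizes sum to at most $B^4e^\tau$, which gives the first assertion.

Consider the function which equals $r$ on $\gamma_r$ for real $r\leq2R$ and equals $2R$ outside $\Omega$. It is $1$-Lipschitz, so the values it takes on $\partial U$ have measure at most $R/10$. By the area bound, the values $r\in[R,2R]$ with $\gamma_r\subset U$ have measure at most $R/8$. The image of $U$ is a union of at most $B$ intervals. It therefore contains at most $R/10+R/8+B\leq R/3$ integers in $[R,2R)$.
\end{proof}

\begin{proposition}\label{prop:log}
There is a viewpoint $u$ with $\Delta(u)+\frac b{2000}\geq\frac{7\pi}6\log n-C$.
\end{proposition}
\begin{proof}
If no viewpoint has a $100$-patch, then $n\leq C(b+\Delta(u))$ by Lemma \ref{lem:count}, and we are done. Otherwise choose an $R$-patch with $R$ maximal over all viewpoints. The maximum exists, since $16R^2\leq n$ by Lemma \ref{lem:patch}. Let $u$ be the new viewpoint $0$ given by that lemma. All deficiencies below are taken at this viewpoint. We estimate $\Delta(u)$ on four disjoint sets of faces.

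\smallskip
\noindent\textit{Faces inside the patch.} Let $\gamma_{r_0}$ be the innermost straight curve. By Lemma \ref{lem:inside}, the faces inside it have total deficiency
\begin{equation}\label{eqn:one}
\Delta_1\geq2\pi\log R-C.
\end{equation}

\noindent\textit{Bad faces.} Call a face \textit{bad} if it lies outside $\gamma_{r_0}$ and is not good. Every irregular face is bad. Let $Z$ be the union of the tiles having a bad face at a corner, and let $B\geq4$ be four times the number of these tiles. Then $b\leq B$. If $\Delta_2$ is the total deficiency of the regular bad faces, then $B\leq4b+16\Delta_2/\delta_1$. Hence
\begin{equation}\label{eqn:two}
\Delta_2+\frac b{2000}\geq\frac BC.
\end{equation}

\noindent\textit{Faces swept by islands.} We claim that there is a set of good faces outside $\gamma_{r_0}$, whose centers lie within $5R$ of a set of at most $B^3$ points, with total deficiency
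\begin{equation}\label{eqn:three}
\Delta_3\geq\frac\pi3\log R-C\log B.
\end{equation}
If $B^4>R/10$, the empty set will do. Otherwise run the growth process. By Lemmas \ref{lem:patch} and \ref{lem:growth}, there is a straight curve $\gamma=\gamma_r$ with $r_0<r<2R$ which no island ever meets. From now on we sum only over the islands outside $\gamma$. They contain all cone points, so $\sum\kappa(A)=2$ at every moment.

Take $\psi$ from Lemma \ref{lem:phase}, using the coordinate $-1/z$. It is defined at all points on or outside $\gamma$ which are not interior to $Z$. In this coordinate, the labels at the ends of an edge $cc'$ differ by
$$\frac{p(c')-p(c)}{p(c)\,p(c')}.$$
By (\ref{eqn:straight}) and Lemma \ref{lem:phase}(1), at each point $x\in\gamma$ the value $\psi(x)$ differs from $-2\arg x$ by less than $\pi/4$ in $\R/\frac\pi2\Z$. Hence $\int_\gamma d\psi=-4\pi$.

Define the \textit{charge} of an island to be $q(A)=\frac1{2\pi}\int_{\partial A}d\psi$. By Stokes' theorem, charges are constant during a move, add when islands are united, and satisfy $\sum q(A)=2$. Initially $\sum|q(A)|\leq\length(\partial Z)\leq B$, and this bound persists. By Lemma \ref{lem:phase}(3), the number $k(A)=q(A)+\beta(A)$ is an integer. Moreover $\sum(k(A)-1)=\sum q(A)-\sum\kappa(A)=0$. So during every timed move, Lemma \ref{lem:arithmetic} gives
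\begin{equation}\label{eqn:rate}
\sum\frac{q(A)^2}{\beta(A)}\geq\frac23.
\end{equation}

Let $A$ be an island outside $\gamma$ at the start of a timed move. Call a component of $X\backslash A$ \textit{essential} if it contains $\gamma$ or another island. Any other component is an open disk on which $d\psi$ is defined, and hence exact. So the part $L_t$ of $\partial N_t(A)$ in the essential components satisfies $\int_{L_t}d\psi=2\pi q$, where $q=q(A)$. Its length is at most the current size $s$. Since $\Theta$ is convex and increasing on $[0,1/(3C_2)]$ and $\Theta(0)=0$, Jensen's inequality gives
\begin{equation}\label{eqn:Jensen}
\int_{L_t}\Theta(|d\psi|)\geq s\,\Theta\left(\frac{2\pi|q|}s\right)\geq\frac{4\pi^2q^2}s-\frac{C|q|^3}{s^2}.
\end{equation}

Let $Y$ be the union of the curves $L_t$, $t>0$, over all such islands and all timed moves. The regions swept by different islands, or in different moves, overlap only in measure zero. Let $T$ be the final time. Using the coarea formula, we obtain
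\begin{align*}
\int_Y\Theta(|d\psi|)&\geq\int_0^T\sum\left(\frac{2\pi q^2}\beta-\frac{C|q|^3}s\right)d\tau&&\text{by (\ref{eqn:Jensen}), as }\beta\geq\tfrac14\\
&\geq\int_0^T\left(\frac{4\pi}3-Ce^{-\tau}\right)d\tau&&\text{by (\ref{eqn:rate}), as }s\geq B^3e^\tau\\
&\geq\frac{4\pi}3\log R-C\log B&&\text{by Lemma \ref{lem:growth}.}
\end{align*}
The tiles meeting $Y$ are good, and the faces at their corners lie outside $\gamma_{r_0}$. By Lemma \ref{lem:phase}(2), these faces satisfy (\ref{eqn:three}).

There are at most $B$ moves, at most $B$ islands in each move, and at most $B$ essential components for each island. Since an island is a connected subset of a sphere, each essential component has connected boundary. This boundary has length at most $R/10$, and the corresponding part of $Y$ lies within distance $R$ of it. Choosing a point on each of these boundaries proves the claim.

\smallskip
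\noindent\textit{The remaining faces.} Let $S$ consist of the points just chosen, the center of the patch, and the centers of the tiles of $Z$. All faces used so far have centers within $5R$ of $S$. Let $\Delta_4$ be the total deficiency of the regular faces with centers more than $20R$ from $S$. By the choice of $R$, there is no $2R$-patch for $u$. Lemma \ref{lem:count} gives $n\leq CR^2(B^3+\Delta_4)$, so
\begin{equation}\label{eqn:four}
2\log R\geq\log n-C\log B-\log(1+\Delta_4).
\end{equation}

Combining these estimates, we find
\begin{align*}
\Delta(u)+\frac b{2000}&\geq\frac{7\pi}3\log R+\frac BC-C\log B+\Delta_4&&\text{by (\ref{eqn:one})--(\ref{eqn:three})}\\
&\geq\frac{7\pi}6\log n+\left(\frac BC-C\log B\right)\\
&\qquad+\left(\Delta_4-\frac{7\pi}6\log(1+\Delta_4)\right)&&\text{by (\ref{eqn:four}).}
\end{align*}
Both expressions in parentheses are bounded below by universal constants.
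\end{proof}

The following theorem is part (1) of Theorem \ref{thm:main}. Together with Theorem \ref{thm:lower}, it shows that $V(n)=v_8n-\frac{7\pi}3\log n+O(1)$.

\begin{theorem}\label{thm:upper}
If a hyperbolic link $K$ has a reduced diagram $D$ with $n$ crossings, then
$$\vol(K)\leq v_8n-\frac{7\pi}3\log n-\frac{b(D)}{1000}+C.$$
\end{theorem}
\begin{proof}
Apply Proposition \ref{prop:log} to $p^+$ and to $p^-$. This gives viewpoints with
$$\Delta^+(u^+)+\Delta^-(u^-)\geq\frac{7\pi}3\log n-\frac b{1000}-C.$$
The theorem now follows from Proposition \ref{prop:deficit}.
\end{proof}

\end{document}
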